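\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}

\title{Null-homologous Floer minimal knots are Borromean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Removing a rationally null-homologous knot from a balanced sutured manifold at least doubles the dimension of its sutured Floer homology. Assuming this dimension is nonzero, we find all integrally null-homologous knots for which it is exactly doubled. They are the unknot and the Borromean knots in a summand $\#^{2g}S^1\times S^2$. The result holds for both instanton and Heegaard Floer homology. It also classifies null-homologous Floer simple knots in closed $3$-manifolds, and shows that the null-homotopic ones are trivial.
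\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ denotes either sutured instanton homology over $\mathbb C$ or sutured Heegaard Floer homology over $\bZ/2$. For a knot $K$ in a closed oriented $3$-manifold $Y$, we write $F(Y)$ for $I^\sharp(Y)$ or $\widehat{HF}(Y)$, and $F(Y,K)$ for $KHI(Y,K)$ or $\widehat{HFK}(Y,K)$. If $K$ is rationally null-homologous, then by \cite{OS1,LY1}
\begin{equation}\label{eq:closed}
\dim F(Y,K)\ge \dim F(Y).
\end{equation}
More generally, let $K$ be a knot in a connected balanced sutured manifold $(M,\ga)$ with $[K]=0\in H_1(M,\partial M;\bQ)$. Let $\ga_K$ consist of $\ga$ and two meridians of $K$. Then
\begin{equation}\label{eq:sutured}
\dim F(M\setminus N(K),\ga_K)\ge 2\dim F(M,\ga).
\end{equation}
The knot is \emph{Floer simple} if \eqref{eq:closed} is an equality, and \emph{Floer minimal} if \eqref{eq:sutured} is.

Let $\pi_1'(M)$ be the quotient of $\pi_1(M)$ by the normal closure of the sutures. Li, Xie and Zhang \cite[Theorem 1.4]{LXZ} proved that, when $F(M,\ga)\ne0$, an instanton Floer minimal knot which is trivial in $\pi_1'(M)$ lies in a closed connected summand of $M$. Binns \cite{Binns} proved the Heegaard Floer version without the hypothesis on $\pi'_1(M)$. These theorems leave open which knots occur in the closed summand.

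Several cases of that question are known in Heegaard Floer homology. Ni classified the null-homologous Floer simple knots in $\#^nS^1\times S^2$ \cite{Ni1}. He also showed that null-homotopic Floer simple knots are trivial in irreducible manifolds with nonzero Thurston norm \cite{Ni2}, and Chen \cite{Chen} recently extended this to rationally null-homologous knots. Hedden and Watson \cite{HW} treated fibered knots, and a preprint of Eftekhary \cite{Eft} treats integer homology spheres. We answer the question for all null-homologous knots, with no assumption on the topology of the ambient manifold.

\begin{defn}
Let $B_g\subset\#^{2g}S^1\times S^2$ be the binding of the open book whose page has genus $g$ and one boundary component, and whose monodromy is the identity. A knot $K\subset M$ is \emph{Borromean of genus $g$} if $M=M'\#(\#^{2g}S^1\times S^2)$ and $K$ is the knot $B_g$ in the second summand. The Borromean knot of genus $0$ is the unknot.
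\end{defn}

\begin{thm}\label{thm:main}
Let $(M,\ga)$ be a connected balanced sutured manifold with $F(M,\ga)\neq0$, and let $K\subset M$ be a knot with $[K]=0\in H_1(M,\partial M;\bZ)$. Then $K$ is Floer minimal if and only if it is Borromean.
\end{thm}

The main work is the closed case.

\begin{thm}\label{thm:closed}
Let $Y$ be a closed connected oriented $3$-manifold with $F(Y)\ne0$. A null-homologous knot in $Y$ is Floer simple if and only if it is Borromean.
\end{thm}

The hypothesis $F(Y)\ne0$ is automatic in Heegaard Floer homology. The next theorem reduces the sutured case to the closed one. Its Heegaard Floer version is Binns's theorem, and we give a short proof that covers both theories.

\begin{thm}\label{thm:summand}
Let $(M,\ga)$ be a connected balanced sutured manifold with $F(M,\ga)\neq0$, and suppose $[K]=0\in H_1(M,\partial M;\bQ)$. Then $K$ is Floer minimal if and only if it is a Floer simple knot in a closed connected summand of $M$.
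\end{thm}

Under the hypotheses of \cite[Theorem 1.4]{LXZ}, the closed summand turns out to play no role.

\begin{cor}\label{cor:unknot}
Suppose $F(M,\ga)\ne0$ and one of the following holds:
\begin{enumerate}
\item $K$ is trivial in $\pi_1'(M)$;
\item $[K]=0\in H_1(M,\partial M;\bZ)$, and $M$ has at most one $S^1\times S^2$ summand.
\end{enumerate}
Then $K$ is Floer minimal if and only if it is the unknot. In particular, if $F(Y)\neq 0$, every null-homotopic Floer simple knot in $Y$ is trivial.
\end{cor}

\begin{proof}
Theorem \ref{thm:main} applies in both cases. A Borromean knot of genus $g\ge1$ requires $2g$ summands $S^1\times S^2$. It represents the nontrivial element $\prod[a_i,b_i]$ of a free factor of rank $2g$ of $\pi_1'(M)$. For the last statement, take $M=Y\setminus B^3$.
\end{proof}

\begin{rem}
Simple knots in lens spaces show that $\bZ$ cannot be replaced by $\bQ$ in Theorem \ref{thm:main}. We do not classify Floer simple knots of order greater than one in homology. Their conjectured classification in lens spaces would imply the Berge conjecture; see \cite{Ni1}. An isomorphism between sutured instanton and Heegaard Floer homology has recently been announced \cite{Iso}, but we do not use it.
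\end{rem}

To prove Theorem \ref{thm:closed}, we consider the product $\Omega_S$ of the actions on $F(Y)$ of a basis of $H_1(S)$, where $S$ is a Seifert surface. This operator factors through the Floer homology of the complement of $S$. For a Floer simple knot its rank is as large as the factorization permits. For suitable $S$, this forces all the genus of $S$ into Seifert fibered pieces of the exterior. Capping off these pieces cannot lower the rank of $\Omega_S$, and this gives enough control on the remaining planar surface to show that $K$ is fibered.

The use of homology actions on Floer simple knots goes back to Ni \cite{Ni1}. A chain-level factorization of a product of $2g$ operators through the top term of knot Floer homology is the main step in J.~Wang's recent work \cite{Wang} on knots in $S^3$. The grading argument for Theorem \ref{thm:summand} is a form of Kim's linking number obstruction \cite[Proposition 4]{Kim}.

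Section \ref{sec:tools} collects the Floer-theoretic tools. The three theorems are proved in Section \ref{sec:proofs}.

\section{Sutured manifolds and their Floer homology}\label{sec:tools}

To make contact handle maps covariant, we let $F(M,\ga)$ be the homology of $(-M,-\ga)$. This does not affect dimensions. The symbol $\doteq$ means equality up to a nonzero scalar.

In both theories $F$ can be computed from a closure; for Heegaard Floer homology this is due to Lekili \cite{Lek}. Below we mostly cite the instanton statements. Li and Ye \cite{LY2} carry over the constructions with closures to Heegaard Floer homology over $\bZ/2$.

\subsection{Gradings and surgery maps}
We use the following known properties.

\smallskip\noindent\textbf{(F1)} \cite{KM,Juh,Li2}. Product sutured manifolds have $\dim F=1$. If $M$ is irreducible, then $F(M,\ga)\ne0$ exactly when $(M,\ga)$ is taut. For closed $Y$ we have $F(M\#Y)=F(M)\otimes F(Y)$. If both summands have boundary, there is an extra factor of dimension $2$. Reversing the orientation of $M$ replaces $F$ by its dual.

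\smallskip\noindent\textbf{(F2)} \cite{KM,GL,LY1}. Each $\sigma\in H^1(M)=H_2(M,\partial M)$ defines a relative grading on $F(M,\ga)$. These gradings are compatible and linear in $\sigma$. The \emph{width} $w(\sigma)$ is the difference between the largest and smallest gradings that occur. Dimensions and widths are unchanged when $M$ or $\ga$ is reversed.

Let $\Sigma$ be a surface without sphere components which is closed, or admissible in the sense of \cite{LXZ}, or has essential boundary meeting the sutures minimally on a union of tori. Then $\Sigma$ determines an absolute grading. For closed surfaces it is linear in $[\Sigma]\in H_2(M)$, and adding a closed class to $\Sigma$ adds its grading. Put
\[
\|\Sigma\|=\tfrac12|\partial\Sigma\cap\ga|-\chi(\Sigma).
\]
The adjunction inequality says that the $\Sigma$-grading has absolute value at most $\frac12\|\Sigma\|$. We call $\frac12\|\Sigma\|$ the \emph{top} grading.

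If $\Sigma$ has no closed components, the top summand is the Floer homology of the manifold obtained by decomposing along $\Sigma$, compatibly with the other gradings. Decomposing along a product disk, or along a product annulus whose ends are nonseparating in $R_\pm(\ga)$, induces an isomorphism.

\smallskip\noindent\textbf{(F3)} \cite{Ni1,DLVW}. A loop $\beta\subset M$ defines a grading-preserving operator $A_\beta$. These operators give an action of the exterior algebra on $H_1(M,\partial M)/\mathrm{Tors}$. The module $F(\#^kS^1\times S^2)$ is free of rank one.

Integral surgery on a link $L=L_1\cup\dots\cup L_k$ induces a map $u$, which preserves the gradings of surfaces disjoint from $L$. Surgery on the dual link induces a map $u^\dagger$ in the opposite direction. It is the transpose of the map $u$ for $-M$. The composite cobordism is $M\times I$ surgered along the loops $L_i$, and
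\begin{equation}\label{eq:loop}
u^\dagger u\doteq A_{L_1}\cdots A_{L_k}.
\end{equation}
The identifications in (F1) and (F2), and all maps in this section, commute up to scalars with surgery maps and loop actions supported away from them.

\subsection{Contact handles and bypasses}
We also need the maps that change the boundary.

\smallskip\noindent\textbf{(F4)} \cite{BS1,BS2,Li1}. A contact $1$-handle induces an isomorphism. A contact $2$-handle attached along a curve $c$ meeting $\ga$ twice induces a map $h_c:F(M)\to F(M[c])$. Up to a $1$-handle isomorphism, this is the surgery map of a push-off of $c$ with the boundary framing. A bypass attached along an arc $\alpha$ induces a map $\psi_\alpha$, which fits into the bypass exact triangle. Maps of disjoint attachments commute, and trivial bypasses induce isomorphisms.

An attaching arc $\alpha$ meets three strands of $\ga$, which we draw horizontally. We choose left and right so that the bypass joins the upper two strands on the right of $\alpha$ and the lower two on its left. The bypass is then trivial if the upper half of $\alpha$ cuts off a disk on its left, or the lower half cuts off a disk on its right, and this disk meets $\alpha$ nowhere else.

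\smallskip\noindent\textbf{(F5)} \cite[\S3.2]{LY1}. Let $c$ be as above, and let $\Ga_n$ be the result of twisting $\ga$ along $c$ a total of $n$ times. Pushing the ends of the cocore of the $2$-handle off the suture gives two vertical arcs in $M[c]$. Let $(M,\Ga_\pm)$ be their exteriors, each with a meridional suture. For one direction of twisting, there are exact triangles
\begin{gather*}
F(M,\Ga_n)\xrightarrow{\psi_\pm}F(M,\Ga_{n+1})\to F(M,\Ga_\pm)\to F(M,\Ga_n),\\
F(M,\Ga_n)\to F(M,\Ga_{n+1})\xrightarrow{h_{n+1}}F(M[c])\to F(M,\Ga_n).
\end{gather*}
Here $h_n$ is the $2$-handle map, and $h_{n+1}\psi_\pm\doteq h_n$. All these maps preserve the gradings of surfaces disjoint from $c$. If $c$ has infinite order in $H_1(M)$, then $h_n$ is onto for large $n$. For such $n$,
\begin{equation}\label{eq:growth}
\dim F(M[c])=\dim F(M,\Ga_{n+1})-\dim F(M,\Ga_n)\le \dim F(M,\Ga_\pm),
\end{equation}
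and the same holds in each grading of a surface disjoint from $c$. Taking $c$ to be the meridian of a knot gives \eqref{eq:closed} and \eqref{eq:sutured}.

\begin{lem}\label{lem:cap}
Let the balanced sutured manifold $W$ be obtained from $M$ by capping off a suture $\delta$ with $D^2\times I$. If $\delta$ has infinite order in $H_1(M)$, then $\dim F(W)\le\dim F(M)$. If equality holds, each $\sigma\in H^1(W)$ has the same width on $F(W)$ and $F(M)$.
\end{lem}

\begin{proof}
Slide the ends of the core of $D^2\times I$ onto the sutures of $W$, and represent $\sigma$ by a surface disjoint from this arc. Apply the graded form of \eqref{eq:growth} with $c=\delta$.
\end{proof}

Now let $T$ be a torus component of $\partial M$. Write $F(s)$ for the homology with two sutures of slope $s$ on $T$ and fixed sutures elsewhere. Let $\Sigma$ meet $T$ in coherently oriented essential curves, and put $\phi(s)=\partial\Sigma\cdot s$. For a basis $s,s'$ of $H_1(T)$, taken in the appropriate order, the two bypass triangles have the form
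\begin{equation}\label{eq:degrees}
F(s)\xrightarrow{\ \mp\phi(s')/2\ }F(s+s')\xrightarrow{\ \mp\phi(s)/2\ }F(s')\longrightarrow F(s).
\end{equation}
The labels are the degrees for the $\Sigma$-grading. This is \cite[Proposition 4.14]{LY1}, in the form given in \cite[\S2.2]{LY3}. It is stated there for knot exteriors, but the degrees are computed by counting stabilizations in a collar of $T$.

\begin{lem}\label{lem:proportion}
If $\dim F(s+s')=\dim F(s)+\dim F(s')$, then
\[
\phi(s')\dim F(s)=\phi(s)\dim F(s').
\]
\end{lem}

\begin{proof}
Both triangles \eqref{eq:degrees} are short exact sequences. Let $m(\cdot)$ be the sum of the gradings of a homogeneous basis. For both choices of sign,
\[
m(s+s')=m(s)+m(s')\mp\tfrac12\big(\phi(s')\dim F(s)-\phi(s)\dim F(s')\big).\qedhere
\]
\end{proof}

\subsection{Closed surfaces and the Thurston norm}
We need Thurston norm detection for surfaces that may have closed components.

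\begin{prop}\label{prop:norm}
Let $W$ be irreducible, with nonempty boundary consisting of incompressible tori that each carry two essential sutures. Let $\Sigma$ be an incompressible norm-minimizing surface without sphere components. Suppose that on each torus $\partial\Sigma$ is empty, or is coherently oriented and meets the sutures minimally and nontrivially. Then the top $\Sigma$-grading of $F(W)$ is nonzero. In particular, $w([\Sigma])=\|\Sigma\|$.
\end{prop}

\begin{proof}
Torus components have grading zero, so we discard them. Write $\Sigma=\Sigma_0\sqcup R_1\sqcup\dots\sqcup R_k$, where the $R_i$ are the closed components. The decomposition along $\Sigma$ is taut \cite{Gab}, so the case $k=0$ follows from (F1) and (F2).

In Heegaard Floer homology, take a closure of the decomposition along $\Sigma_0$. The closure surface and the $R_i$ together form a taut surface. The claim is then the nonvanishing theorem for closed manifolds; see \cite{OS2} and \cite[Theorem 2.7]{Ni3}.

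The corresponding instanton theorem requires a bundle that is odd on the surface, so here we argue differently. Choose nonseparating curves $J_i\subset R_i$, and let $R_i'$ be a parallel copy of $R_i$. Drill out the $J_i$, and put on each new torus two sutures with the slope of the surface framing.

Decomposing the drilled manifold along $\pm(\Sigma\setminus\bigcup J_i)$ gives the decomposition of $W$ along $\pm\Sigma$, with pairs of parallel essential sutures added. Both results are taut, and the decomposing surface has no closed components. Hence its class has width $\|\Sigma\|$. This is also the class of $\Sigma_0\cup\bigcup R_i'$, so the drilled manifold is nonzero in the joint top grading of $\Sigma_0,R_1',\dots,R_k'$. It therefore suffices to show that vanishing of this joint top summand persists when one curve $J=J_i$ is drilled out.

Choose a closure to which $\Sigma_0$ extends. Replace $N(J)$ by a manifold $Q$ with torus boundary, and twist the bundle along a $1$-cycle $\omega\subset Q$. Let $V(Q,\omega)$ be the simultaneous generalized eigenspace that defines the joint top summand. Call $Q$, with its gluing, \emph{null} if $V(Q,\omega)=0$ for every $\omega$. By Floer's exact triangle \cite{Sca}, if the surgeries on a knot in $Q$ along two slopes of distance one are null, then all surgeries on that knot are null.

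Let $\mu,\lambda$ be the meridian and the surface framing of $J$. The $\lambda$-filling is null by adjunction \cite[Proposition 7.5]{KM}, because $R_i'$ compresses there. In Floer's triangle the extra twist along the core can be placed on any one of the three fillings. Placing it on the $\lambda$-filling, and then on the $\mu$-filling, gives
\[
0=V(\mu,0)\cong V(\mu+\lambda,0)\cong V(\mu,J).
\]
So the $\mu$-filling is null, and hence so is every solid torus.

Surgery on an unknot now shows that the connected sum of a solid torus with a lens space or $S^1\times S^2$ is null. Next, the trefoil exterior is null for every gluing. Indeed, refilling one exceptional fiber along the fiber slope gives such a connected sum, and an adjacent slope gives a solid torus.

Finally, consider surgeries on the Bing double of the core of a solid torus. They are null if one coefficient is $\infty$. They are also null if both coefficients are $1$, since the result is a trefoil exterior. Thus they are all null. The $(0,0)$-surgery is $P\times S^1$, where $P$ is a once-punctured torus.

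Glue in $P\times S^1$ with $S^1$ along $\lambda$, and let $\omega$ be the sum of two dual curves in $P$. This is how a torus boundary component is closed up in \cite[\S7]{KM}. Excision along tori \cite[Theorem 7.7]{KM} joins this piece to the rest of the auxiliary surface. So $V(P\times S^1,\omega)=0$ says that the joint top summand vanishes after $J$ is drilled out.
\end{proof}

\section{Properties of Floer minimal knots}\label{sec:proofs}

\subsection{Minimality and closed summands}

\begin{prop}\label{prop:reducible}
Let $(M,\ga)$ be connected and balanced, with $F(M,\ga)\ne0$ and $[K]=0\in H_1(M,\partial M;\bQ)$. If $M\setminus K$ is irreducible, then $K$ is not Floer minimal.
\end{prop}

\begin{proof}
Suppose it is. By \eqref{eq:growth}, there is a longitude $s$ of $K$ such that the homologies of the exterior satisfy
\begin{equation}\label{eq:additive}
\dim F(s+\mu)=\dim F(s)+\dim F(\mu).
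\end{equation}
The exterior with meridional sutures is taut, since $F(\mu)\neq0$. We apply the Gabai--Scharlemann hierarchy in the form of \cite[Theorem 2.9]{LXZ}. It gives a sequence of decompositions along admissible surfaces disjoint from $K$, each of which keeps the exterior taut. The last manifold contains an admissible surface $\Sigma$ that meets $K$, with all intersections of the same sign.

The bypass triangle preserves the grading of a surface disjoint from $K$. Hence \eqref{eq:additive} holds in each such grading, and by (F2) it passes to each decomposed manifold. In the last one, $\Sigma$ has $\phi(\mu)=0$ and $\phi(s)\ne0$. Lemma \ref{lem:proportion} gives $F(\mu)=0$, contrary to tautness.
\end{proof}

\subsection{Seifert surfaces and the homology action}\label{sec:action}
Let $K$ be a null-homologous knot in a closed manifold $Y$, with exterior $X$. Let $S$ be a connected Seifert surface of genus $g$, and let $N=Y\setminus(S\times I)$ be its sutured complement. For a basis $\beta_1,\dots,\beta_{2g}$ of $H_1(S)$, put
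\[
\Omega_S=A_{\beta_1}\cdots A_{\beta_{2g}}:F(Y)\to F(Y).
\]
Up to sign, this does not depend on the basis.

Choose arcs $a_1,\dots,a_{2g}$ that cut $S$ into a disk. Push the curves $c_i=\partial(a_i\times I)$ slightly into $N$ to obtain a framed link $J$. Surgery on $J$ turns $N$ into $N_0=Y\#(S\times I)$, and $F(N_0)=F(Y)$. Let
\[
\iota:F(N)\to F(Y),\qquad \pi:F(Y)\to F(N)
\]
be the surgery maps of $J$ and of its dual link. Thus $\iota$ is the composite of the $2$-handle maps $h_{c_i}$.

In $H_1(N_0,\partial N_0)=H_1(Y)$, the components of the dual link represent the basis of $H_1(S)$ dual to the arcs. By \eqref{eq:loop},
\begin{equation}\label{eq:factor}
\iota\pi\doteq\Omega_S,\qquad\text{and so}\qquad \rank\Omega_S\le\dim F(N).
\end{equation}
We call $S$ \emph{sharp} if equality holds. Since $\pi$ is the transpose of the map $\iota$ for $-Y$, the surface is sharp exactly when $\iota$ is injective for both orientations of $Y$.

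Let $\Ga_n$ be the longitudinal sutures on $\partial X$ given by (F5) with $c=\mu$, so that $h_n$ maps $F(X,\Ga_n)$ to $F(Y)$.

\begin{lem}\label{lem:edge}
Suppose $K$ is Floer simple. For all large $n$ and every Seifert surface $S$, the map $h_n$ is injective on each $S$-graded summand.
\end{lem}

\begin{proof}
Let $d=\dim F(Y)$. By \eqref{eq:growth}, there is an $n_0$ such that, for $n\ge n_0$, the maps $\psi_\pm$ are injective, $h_n$ is onto, and $\dim F(X,\Ga_{n+1})=\dim F(X,\Ga_n)+d$. Fix $n\geq n_0$. Suppose $h_n(z)=0$ for some nonzero homogeneous $z$, and let the gradings of $F(X,\Ga_n)$ lie in $[-C,C]$.

The maps $\psi_\pm$ have degrees $\mp\frac12$. So if $|i|\le k/2-C$, every graded summand of $F(X,\Ga_n)$ is carried into grading $i$ of $F(X,\Ga_{n+k})$ by some composite of $k$ bypass maps. These composites are injective and compatible with the maps $h$. Hence, on grading $i$, the map $h_{n+k}$ is onto and has nonzero kernel. It follows that
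\[
(k-2C)(d+1)\le\dim F(X,\Ga_{n+k})=\dim F(X,\Ga_n)+kd,
\]
which is false for large $k$.
\end{proof}

Fix one such $n$. By (F2), the top $S$-grading of $F(X,\Ga_n)$ is $F(N)$. Let $\eta:F(N)\to F(Y)$ be the restriction of $h_n$.

\begin{prop}\label{prop:sharp}
If $K$ is Floer simple, then every Seifert surface $S$ is sharp. Moreover, $\eta$ is injective and $\im\eta\subset\im\Omega_S$.
\end{prop}

\begin{proof}
The map $\eta$ is injective by Lemma \ref{lem:edge}. In $Y$, the link $J$ is a $0$-framed unlink. Surgery on it gives $Y_0=Y\#(\#^{2g}S^1\times S^2)$, and the surgery map has the form $u(y)=y\otimes\theta$. Here $\theta\ne0$, since $uu^\dagger\neq 0$ for $Y=S^3$ by (F3).

Let $\eta_0:F(N_0)\to F(Y_0)$ be the analogue of $\eta$ after the surgery. Then $\eta_0\iota\doteq u\eta$, so $\iota$ is injective. The mirror of $K$ is also Floer simple, so $S$ is sharp. In particular, $\im\iota=\im\Omega_S$.

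Represent the $\beta_i$ by loops in $N$ disjoint from the disks bounded by $J$. Their actions commute with $\eta_0$, so
\[
\im\eta\otimes\theta=\eta_0(\im\iota)=\eta_0(\im\Omega_S)\subset\im(\Omega_S\otimes1).\qedhere
\]
\end{proof}

\subsection{Seifert fibered pieces of the exterior}\label{sec:pieces}
In this and the next two subsections, $K$ is null-homologous and Floer simple, and $X$ is irreducible with incompressible boundary. Note that $H_2(X)=H_2(Y)$. Write $x$ for the Thurston norm.

\begin{prop}\label{prop:pieces}
There are an incompressible Seifert surface $S$ of genus $g\ge1$, with $F(N)\neq0$, and disjoint submanifolds $X_j=P_j\times S^1\subset X$ for $1\le j\le g$, such that:
\begin{enumerate}
\item each $P_j$ is a once-punctured torus, and $S\cap X_j=P_j\times\{pt\}$;
\item every class in $H_2(X)$ has intersection number zero with the $S^1$ fiber of every $X_j$.
\end{enumerate}
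\end{prop}

\begin{proof}
\emph{Step 1: the choice of $S$.} The gradings of closed surfaces split $F(X,\Ga_n)$ and $F(Y)$ into summands indexed by elements $\kappa\in H_2(X;\bR)^*$. By Proposition \ref{prop:norm}, the maximum of $2\kappa(\sigma)$ over the nonzero summands of $F(X,\Ga_n)$ is $x(\sigma)$. Choose $\sigma_0\in H_2(X)$ for which this maximum is attained at a single $\kappa$, and fix that $\kappa$. Then $2\kappa=x$ on a nonempty open cone in $H_2(X;\bR)$.

Add a large multiple of $\sigma_0$ to the class of a Seifert surface. The highest grading of the resulting class lies in the $\kappa$-summand. Represent the class by an incompressible norm-minimizing surface with connected boundary, and let $S$ be the component with boundary. Proposition \ref{prop:norm} and adjunction show that the $\kappa$-summand meets the top $S$-grading $F(N)$ nontrivially. Proposition \ref{prop:sharp} then gives
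\begin{equation}\label{eq:nonzero}
\Omega_S\neq0\quad\text{on }F(Y)_\kappa .
\end{equation}
Consequently $H_1(S;\bQ)\to H_1(Y;\bQ)$ is injective. Also, no nonseparating simple closed curve on $S$ acts by zero on $F(Y)_\kappa$.

\emph{Step 2: tori.} Call a closed connected incompressible surface $R\subset X$ of positive genus \emph{extremal} if $2\kappa(R)=-\chi(R)$. By adjunction, the components of an incompressible norm-minimizing representative of a class in the cone are extremal. So extremal surfaces span $H_2(X;\bQ)$.

If $R$ is extremal of genus at least two, then $H_1(R)$ acts by zero on $F(Y)_\kappa$. To see this, let $b\subset R$ be nonseparating. By \eqref{eq:loop}, $A_b$ factors through the surgery on $b$ with the surface framing. There $R$ compresses, so the grading $\kappa(R)$ vanishes by adjunction.

It follows that, for such $R$, every component of $R\cap S$ separates $S$. Since $H^1(Y;\bQ)\to H^1(S;\bQ)$ is onto, we conclude that
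\begin{equation}\label{eq:tori}
\text{the classes }[T\cap S],\text{ for incompressible tori }T\subset X,\text{ span }H_1(S;\bQ).
\end{equation}

Isotope $S$ to meet the JSJ tori of $X$ minimally. Every incompressible torus can be isotoped off the JSJ tori. By \eqref{eq:tori}, the curves in which $S$ meets the JSJ tori therefore separate $S$. So $H_1(S)$ is the direct sum, over the JSJ pieces $Z$, of the groups $H_1(\widehat G)$, where $G=S\cap Z$ and the hat denotes capping off with disks.

Fix a piece $Z$ for which $H_1(\widehat G)\neq0$. This summand is rationally spanned by tori in $Z$ that are not boundary parallel. Hence $Z$ is Seifert fibered, and we may take these tori to be vertical and $G$ to be horizontal. Let $f$ be a regular fiber.

\emph{Step 3: closed classes have intersection zero with $f$.} Otherwise $R\cdot f\neq0$ for some extremal $R$. Incompressible tori can be isotoped off $f$, so $R$ has genus at least two. Choose a vertical torus $T\subset Z$ and a component $b$ of $T\cap S$ that is nonseparating in $S$.

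Since $R\cdot f\ne0$, the class $[R\cap T]\in H_1(T)$ is a nonzero multiple of some component $r$ of $R\cap T$. On the other hand, $b\cdot R=0$ because the components of $R\cap S$ separate $S$. So $b$ and $r$ are parallel on $T$. Then $A_b=\pm A_r=0$ on $F(Y)_\kappa$, contrary to Step 1.

\emph{Step 4: $Z=G\times S^1$.} Let $B$ be the base surface of $Z$, and consider the branched covering $\widehat G\to\widehat B$. Classes dual to vertical tori are pulled back from $\widehat B$, so $H^1(\widehat B;\bQ)\to H^1(\widehat G;\bQ)$ is onto. Cup products show that $\widehat B$ is orientable. Every component of $\widehat G$ has genus at least that of $\widehat B$, so $\widehat G$ is connected and the two genera agree. By the Riemann--Hurwitz formula, the covering either has degree one or is an unbranched covering of tori.

Suppose the degree is at least two. Then each boundary torus of $Z$ contains at least two parallel curves of $\partial G$. All but one of the curves of $\partial G$ bound subsurfaces of $S\setminus G$, and these lie outside $Z$. The remaining curve is parallel to one of them. So $G$ extends to a closed class with nonzero intersection with $f$, contrary to Step 3. Hence the degree is one and $Z=G\times S^1$.

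The genera of these surfaces $G$ add up to $g$, so they contain $g$ disjoint once-punctured tori $P_j$.
\end{proof}

Put $X'=X\setminus\bigcup X_j$ and $S'=S\cap X'$, and let $N'$ be $X'$ cut along $S'$. The manifold $X'$ is connected and irreducible, with incompressible boundary. The surface $S'$ is planar, with boundary curves $\delta_0=\partial S$ and $\delta_j=\partial P_j$, which we orient as the boundary of $S'$.

By Proposition \ref{prop:pieces}(2),
\begin{equation}\label{eq:independent}
\delta_1,\dots,\delta_g\text{ are linearly independent in }H_1(X';\bQ).
\end{equation}
Indeed, a relation could be capped off with copies of the $P_j$ to give a closed class meeting some fiber nontrivially. Also $F(N')\cong F(N)$, since each $P_j\times I\subset N$ is removed by decomposing along a nonseparating product annulus and then a product disk.

\subsection{Capping off handles}
We first treat a single handle.

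\begin{lem}\label{lem:genusone}
Let $S_1$ be a sharp genus one Seifert surface in a closed manifold. Suppose the knot exterior contains $P\times S^1$, meeting $S_1$ in the once-punctured torus $P\times\{pt\}$. Write the sutured complement of $S_1$ as $E\cup(P\times I)$, so that $\partial E$ is a torus with two sutures $\delta_0$ and $\delta_1=\partial P$. If $F(E)\ne0$, then $E$ contains a product disk crossing both sutures.
\end{lem}

\begin{proof}
Let $e$ be a spanning arc of the annulus $S_1\setminus P$. Its two copies in $\partial E$ form a curve $f$ that meets each suture once. Choose a nonseparating curve $b\subset P$ and an essential arc $a_0\subset P$ disjoint from $b$. Extend both ends of $a_0$ by parallel copies of $e$ to obtain an arc $a\subset S_1$, and put $c=\partial(a\times I)$.

The arc $a$ is part of a system cutting $S_1$ into a disk, so $h_c$ is injective by sharpness. Decompose along the product annulus $b\times I$, which is disjoint from $c$. The result $N_1$ is $E$ with a contact $1$-handle attached to $\delta_1$, with core $a_0$. By (F2) and (F3), $h_c$ is injective on $F(N_1)$.

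Both $R_+(N_1)$ and $R_-(N_1)$ are copies of $S_1\setminus b$. For arcs $p,q$ in this surface starting at the same point of $\delta_0$, let $\alpha(p,q)$ be the attaching arc with upper half $p\subset R_+$ and lower half $q\subset R_-$. Let $\ell$ and $r$ be copies of $e$ running along the left and right of the first segment of $a$. They end on $\delta_1$, on the two sides of a foot of the $1$-handle.

Put $\alpha'=\alpha(\ell,a)$, and push it to the left so that it is disjoint from $c$. In $N_1[c]$ the surfaces $R_\pm$ are cut along $a$. So the lower half of $\alpha'$ cuts off a disk on its right, and the bypass is trivial there. Since $h_c\psi_{\alpha'}\doteq\psi_{\alpha'}h_c$, the map $\psi_{\alpha'}$ is injective on $F(N_1)$.

Next put $\alpha=\alpha(\ell,r)$, and place it just to the right of $\alpha'$. The two arcs are disjoint and have parallel upper halves. The bypass along $\alpha'$ joins the upper two strands on its right. Afterwards the upper half of $\alpha$ cuts off a disk on its left, so the bypass along $\alpha$ has become trivial. Since $\psi_{\alpha'}\psi_\alpha\doteq\psi_\alpha\psi_{\alpha'}$, the map $\psi_\alpha$ is injective on $F(N_1)$.

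The arc $\alpha$ lies in $\partial E$ and avoids the $1$-handle, so $\psi_\alpha$ is injective on $F(E)$. Its upper end lies to the left of its lower end on $\delta_1$. Following the strands, we find that the bypass changes the slope of the sutures from $\delta_0$ to $\delta_0+\varepsilon f$, and that the third slope in its triangle is $f$. The sign $\varepsilon=\pm1$ is reversed when the orientation of $E$ is reversed.

Sharpness applies to both orientations. So, for both signs,
\[
\dim F(E,\delta_0\pm f)=\dim F(E,\delta_0)+\dim F(E,f).
\]
Choose a surface in $E$ whose boundary is nonzero in $H_1(\partial E)$. Lemma \ref{lem:proportion} gives
\[
\pm\phi(f)\dim F(E,\delta_0)=\phi(\delta_0)\dim F(E,f).
\]
Hence $\phi(f)=0$. Then $\phi(\delta_0)\ne0$, and so $F(E,f)=0$.

Write $E$ as the connected sum of an irreducible manifold $E_0$ and a closed manifold. The closed summand has nonzero Floer homology, because $F(E,\delta_0)\neq0$. Thus $E_0$ with sutures of slope $f$ is not taut, which means that $f$ bounds a disk.
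\end{proof}

\begin{prop}\label{prop:width}
There is a class $\sigma\in H^1(N')$ that has width zero on $F(N')$ and satisfies $\sigma(\delta_j)=1$ for $1\le j\le g$.
\end{prop}

\begin{proof}
Fix $j$. For each $i\neq j$, take two dual curves in $P_i$ and place them in different fibers of $P_i\times S^1$. Surgery on them with the surface framing turns $X_i$ into a solid torus with meridian $\delta_i$; this undoes the $(0,0)$-surgery on the Bing double of its core.

After all these surgeries, $S$ caps off to a genus one Seifert surface $S_j$. Its sutured complement is $E_j\cup(P_j\times I)$, where $E_j$ is obtained from $N'$ by capping off the sutures $\delta_i$ with $i\ne0,j$. If $u$ is the surgery map, then \eqref{eq:loop} gives $\Omega_S\doteq u^\dagger\,\Omega_{S_j}\,u$. Therefore
\[
\dim F(N')=\rank\Omega_S\le\rank\Omega_{S_j}\le\dim F(E_j)\le\dim F(N').
\]
The equality is Proposition \ref{prop:sharp}, and the middle inequality is \eqref{eq:factor}. The last inequality is Lemma \ref{lem:cap}, which applies at each capping by \eqref{eq:independent}.

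So equality holds throughout, and $S_j$ is sharp. Lemma \ref{lem:genusone} provides a product disk in $E_j$. Its class $\sigma_j\in H^1(E_j)$ has width zero, and $\sigma_j(\delta_j)=1$ for a suitable orientation. By the equality case of Lemma \ref{lem:cap}, $\sigma_j$ also has width zero on $F(N')$. It vanishes on $\delta_i$ for $i\neq 0,j$. Take $\sigma=\sum_j\sigma_j$.
\end{proof}

\subsection{Fiberedness}

\begin{prop}\label{prop:fibered}
The sutured manifold $N'$ is a product. Hence $K$ is fibered with fiber $S$.
\end{prop}

\begin{proof}
Since $S'$ is planar, a class in $H^1(S')$ is determined by its values on $\partial S'$. So the restrictions of $\sigma$ to $R_\pm(N')$ agree, and $\sigma$ extends to $X'$. On each torus of $\partial X'$, put two sutures that each meet $\partial S'$ once. Let $\xi=[S']$.

The top and bottom $S'$-gradings of $F(X')$ are the homologies of $N'$ with the two orientations of its sutures. Both are nonzero, and $\sigma$ has width zero on both. Therefore, for large $m$,
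\[
w(m\xi+\sigma)+w(m\xi-\sigma)=2m\,w(\xi)=2m\|S'\|.
\]
Let $\Sigma_\pm$ be representatives of $m\xi\pm\sigma$ as in Proposition \ref{prop:norm}. For large $m$ their boundaries meet the sutures in a total of $2m$ times as many points as $\partial S'$ does. So that proposition gives
\begin{equation}\label{eq:euler}
-\chi(\Sigma_+)-\chi(\Sigma_-)=-2m\chi(S')=2m(g-1).
\end{equation}

We now use Thurston's cut-and-paste construction \cite{Thu}. Arrange that $\partial\Sigma_\pm$ are linear on each torus and that all closed curves of $\Sigma_+\cap\Sigma_-$ are essential in $X'$. Let $C$ be the oriented sum of $\Sigma_+$ and $\Sigma_-$. It represents $2m\xi$ and has no sphere components. Its boundary consists of $2m$ coherent copies of each $\delta_j$, for $0\le j\le g$.

By \eqref{eq:independent}, each component of $C$ with nonempty boundary contains equally many copies of every $\delta_j$. So the number $k$ of such components is at most $2m$, and
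\[
-\chi(C)\ge 2m(g+1)-2k\ge 2m(g-1).
\]
By \eqref{eq:euler}, equality holds. Thus the components $C_1,\dots,C_{2m}$ with boundary are planar, and each has one boundary curve on every torus. Every essential simple closed curve in $C_i$ is then homologous, up to sign, to a nonempty sum of distinct $\delta_j$ with $j\ge1$. In particular, $\sigma$ is nonzero on it.

Each double curve of $\Sigma_+\cup\Sigma_-$ gives a product disk or product annulus in $X'\setminus C$. Decomposing along all of these gives the sutured manifold $U=X'\setminus(\Sigma_+\cup\Sigma_-)$. The class $2\sigma=[\Sigma_+]-[\Sigma_-]$ vanishes on $H_1(U)$. Hence none of the product annuli has an end on any $C_i$. The components of $R_\pm(U)$ that lie in some $C_i$ are therefore obtained by cutting $C_i$ along arcs. They contain no essential curve of $C_i$, so they are disks.

Each of these disks meets $\partial X'$, and so does the component of $R(U)$ across its suture. That component is therefore also such a disk. So each component of $\partial U$ that meets $\bigcup C_i$ is a sphere with one suture. This sphere bounds a ball in $X'$, necessarily on the side of $U$. The ball contains no closed component of $\Sigma_\pm$, by incompressibility, so it is a product component of $U$.

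Regluing along the product disks, we see that every component of $X'\setminus C$ adjacent to some $C_i$ is a product with both ends in $\bigcup C_i$. As $X'$ is connected, it fibers over the circle with fiber $C_1$, and $[C_1]=\xi$. The incompressible surface $S'$ represents the same class, so it is isotopic to a fiber.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:summand}]
If $K$ lies in a closed summand, then by (F1) it is Floer minimal exactly when it is Floer simple in that summand.

Now suppose $K$ is Floer minimal. Write $M=M'\#M''$ with $K\subset M'$ and $M'\setminus K$ irreducible. Suppose $M'$ has boundary. Since $F(M,\ga)\neq0$, adjunction shows that $M'$ is balanced, as in the proof of \cite[Theorem 1.4]{LXZ}. By (F1), $F(M')\neq0$ and $K$ is Floer minimal in $M'$. This contradicts Proposition \ref{prop:reducible}, so $M'$ is closed.
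\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The knot homology of $B_g$ has dimension $2^{2g}$ \cite{OS1,LY4}, as does $F(\#^{2g}S^1\times S^2)$. By (F1), Borromean knots are Floer simple.

Conversely, let $K$ be null-homologous and Floer simple. By (F1), we may split off a closed summand and assume that $X$ is irreducible. If $\partial X$ is compressible, then $X$ is a solid torus and $K$ is the unknot in $S^3$. Otherwise, by Proposition \ref{prop:fibered}, $K$ is the binding of an open book $(S,\varphi)$.

We finish as in \cite{HW}. The manifold $N$ is a product, and $\iota$ sends a generator of $F(N)$ to the contact invariant of $(S,\varphi)$. This invariant vanishes for overtwisted contact structures \cite{BS1}. Since $S$ is sharp, both $(S,\varphi)$ and $(S,\varphi^{-1})$ support tight contact structures. By \cite{HKM}, both $\varphi$ and $\varphi^{-1}$ are right-veering. So $\varphi$ fixes every arc up to isotopy and is the identity. Hence $K=B_g$.
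\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $K$ is Floer minimal. By Theorem \ref{thm:summand}, it is a Floer simple knot in a closed summand $Y$, and $F(Y)\ne0$ by (F1). Since $H_1(Y)$ is a direct summand of $H_1(M,\partial M)$, the knot is null-homologous in $Y$. By Theorem \ref{thm:closed}, it is Borromean. The converse follows from the same two theorems.
\end{proof}

\begin{thebibliography}{DLVW}

\bibitem[BS1]{BS1} J. Baldwin and S. Sivek, \emph{Instanton Floer homology and contact structures}, Selecta Math. 22 (2016).

\bibitem[BS2]{BS2} J. Baldwin and S. Sivek, \emph{Khovanov homology detects the trefoils}, Duke Math. J. 171 (2022).

\bibitem[Bin]{Binns} F. Binns, \emph{On Heegaard Floer minimal knots in sutured manifolds}, arXiv:2505.19268.

\bibitem[Che]{Chen} Z. Chen, \emph{Rationally null-homologous Floer simple knot}, arXiv:2611.12522.

\bibitem[DLVW]{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).

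\bibitem[Eft]{Eft} E. Eftekhary, \emph{Knots in homology spheres which have simple knot Floer homology are trivial}, arXiv:1003.0737.

\bibitem[Gab]{Gab} D. Gabai, \emph{Foliations and the topology of $3$-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[GL]{GL} S. Ghosh and Z. Li, \emph{Decomposing sutured monopole and instanton Floer homologies}, Selecta Math. 29 (2023).

\bibitem[HW]{HW} M. Hedden and L. Watson, \emph{On the geography and botany of knot Floer homology}, Selecta Math. 24 (2018).

\bibitem[HKM]{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem[Iso]{Iso} \emph{Sutured instanton homology is isomorphic to sutured Heegaard Floer homology}, preprint, arXiv:2612.38353.

\bibitem[Juh]{Juh} A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).

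\bibitem[Kim]{Kim} J. Kim, \emph{Links of second smallest knot Floer homology}, arXiv:2011.11810.

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).

\bibitem[Lek]{Lek} Y. Lekili, \emph{Heegaard Floer homology of broken fibrations over the circle}, Adv. Math. 244 (2013).

\bibitem[Li1]{Li1} Z. Li, \emph{Gluing maps and cobordism maps in sutured monopole and instanton Floer theories}, Algebr. Geom. Topol. 21 (2021).

\bibitem[Li2]{Li2} Z. Li, \emph{Contact structures, excisions, and sutured monopole Floer homology}, arXiv:1811.11634.

\bibitem[LXZ]{LXZ} Z. Li, Y. Xie and B. Zhang, \emph{On Floer minimal knots in sutured manifolds}, arXiv:2108.10933.

\bibitem[LY1]{LY1} Z. Li and F. Ye, \emph{Instanton Floer homology, sutures, and Heegaard diagrams}, J. Topol. 15 (2022).

\bibitem[LY2]{LY2} Z. Li and F. Ye, \emph{Instanton Floer homology, sutures, and Euler characteristics}, arXiv:2101.05169.

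\bibitem[LY3]{LY3} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology I: the main theorem}, arXiv:2206.10077.

\bibitem[LY4]{LY4} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology II: applications}, arXiv:2209.11018.

\bibitem[Ni1]{Ni1} Y. Ni, \emph{Homological actions on sutured Floer homology}, Math. Res. Lett. 21 (2014).

\bibitem[Ni2]{Ni2} Y. Ni, \emph{Some applications of Gabai's internal hierarchy}, Adv. Math. 250 (2014).

\bibitem[Ni3]{Ni3} Y. Ni, \emph{Property G and the $4$-genus}, arXiv:2007.03721.

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).

\bibitem[Sca]{Sca} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).

\bibitem[Thu]{Thu} W. Thurston, \emph{A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986).

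\bibitem[Wan]{Wang} J. Wang, \emph{On the top and next-to-top terms of knot Floer homology}, arXiv:2612.31249.

\end{thebibliography}

\end{document}
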